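\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\dia}{\mathsf{dia}}
\newcommand{\ct}{c_{\mathsf T}}
\newcommand{\embeds}{\rightsquigarrow}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\hull}{\overline N}
\newcommand{\Trees}{\mathsf{Trees}}
\newcommand{\TW}{\mathsf{Treewidth}}
\newcommand{\eps}{\varepsilon}

\title{\bf Diamond minors and the distortion of random embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that one minor of a graph $G$ governs how well its shortest-path metrics embed into random trees. If the largest diamond minor of $G$ has level $k\ge1$, then the worst-case distortion is $\Omega(k)$, and it is $O(k\log r)$ when $G$ excludes $K_r$. Hence it is $\Theta(k)$ throughout every proper minor-closed family, and $O(k^2)$ for arbitrary graphs. We also find a new obstruction for richer targets. For every $k$ there is a minor-closed family of treewidth $2k$ that does not embed into random $K_{2k+1}$-minor-free graphs, although all its subfamilies closed under 2-sums are series-parallel.
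\end{abstract}

\section{Introduction}

Assigning positive lengths to the edges of a connected graph $G$ turns its vertex set into a metric space, said to be {\em supported on $G$}. We ask how far such a metric can be from a tree metric when randomness is allowed, and which feature of $G$ is responsible.

A {\em stochastic $D$-embedding} of $(X,d)$ into a family of metric spaces is a random map $f$ into a random member $(Y,d_Y)$ such that, for all $x,y\in X$,
\[
d_Y(f(x),f(y))\ge d(x,y)\ \text{ always},\qquad \E\, d_Y(f(x),f(y))\le D\cdot d(x,y).
\]
Let $\ct(G)$ be the infimum of those $D$ for which every metric supported on $G$ has a stochastic $D$-embedding into trees. For graph families we write $\cF\embeds\cG$ if, for a single $D$, every metric supported on $\cF$ has a stochastic $D$-embedding into the metrics supported on $\cG$.

\medskip\noindent{\bf Random trees, cuts and flows.}
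The number $\ct(G)$ bounds the multi-commodity flow/cut gap of $G$ \cite{GNRS} and the competitive ratio of oblivious routing in $G$ \cite{Rac,AF}. Following Bartal \cite{Bar}, Fakcharoenphol, Rao and Talwar \cite{FRT} proved that $\ct(G)=O(\log n)$ for $n$-vertex graphs. Gupta, Newman, Rabinovich and Sinclair \cite{GNRS} conjectured that the flow/cut gap is bounded in every proper minor-closed family, and two recent preprints prove this for planar graphs and for bounded treewidth \cite{OA1,OA2}. Random trees are a stronger tool, and they are not always available in these families.

\subsection{What prevents a random embedding?}

The {\em diamond graph} $\diamondsuit_0$ is an edge, and $\diamondsuit_{k+1}$ arises from $\diamondsuit_k$ by replacing every edge with two parallel paths of length two. These graphs are series-parallel, that is, they have treewidth at most two. Nevertheless $\ct(\diamondsuit_k)=\Omega(k)$ \cite{GNRS}.

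Positive results have been found one family at a time. Outerplanar graphs have $\ct=O(1)$ \cite{GNRS}. For $k$-outerplanar graphs, the bound $2^{O(k)}$ of Chekuri et al.\ \cite{CGNRS} was recently improved to $k^{O(1)}$ by Chang, Conroy, Eliot, Le and Vinayak \cite{CCELV}. Lee and Sidiropoulos \cite{LS13} proved $\ct\le(4k)^{k^3+1}$ for pathwidth $k$, which covers every family that excludes a tree. For other targets, graphs of bounded genus embed into random planar graphs \cite{IS}.

\medskip\noindent{\bf Sums of graphs.}
A {\em 2-sum} of two graphs glues them along an edge, which may then be deleted. Let $\oplus_2\cF$ be the closure of $\cF$ under 2-sums and gluing at a vertex. Extending work of Carroll and Goel \cite{CG}, Chakrabarti, Jaffe, Lee and Vincent generalized the diamond obstruction as follows (one case is from \cite{LS13}).

\begin{theorem}[\cite{CJLV}]\label{thm:cjlv}
If $\cG$ is minor-closed and $\oplus_2\cF\embeds\cG$, then $\cF\subseteq\cG$.
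\end{theorem}

Lee and Sidiropoulos \cite{LS13} observed that the outlook is better for families not closed under 2-sums. This leaves two questions. Do diamonds account for all of the distortion of tree embeddings? Do 2-sums account for all failures of random embeddings into other minor-closed families?

\subsection{Results and techniques}

Let $\dia(G)$ be the largest $k$ such that $\diamondsuit_k$ is a minor of $G$. Our main theorem answers the first question.

\begin{theorem}\label{thm:main}
If $G$ is a connected graph with $\dia(G)=k$ and no $K_r$ minor, then
\[
k\ \lesssim\ \ct(G)\ \lesssim\ (k+1)\log r .
\]
In particular, $\ct(G)\lesssim(k+1)^2$ for every connected graph with $\dia(G)=k$.
\end{theorem}

Thus diamonds are to tree embeddings what grids are to treewidth. For each individual planar graph, or each member of any proper minor-closed family, the theorem determines $\ct(G)$ up to a constant factor. The positive results on trees quoted above become special cases.

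\begin{corollary}\label{cor:main}
If $H$ is a series-parallel graph on $h\ge2$ vertices, then $H$-minor-free graphs have $\ct=O(h\log h)$. Hence a minor-closed family satisfies $\cF\embeds\Trees$ if and only if it omits a series-parallel graph. Also, $\ct=O(k)$ for $k$-outerplanar graphs, and $\ct=O(k\log(k+2))$ for pathwidth $k$.
\end{corollary}

So for trees, Theorem \ref{thm:cjlv} describes the only obstruction. The answer to the second question is nevertheless negative, in a strong form.

\begin{theorem}\label{thm:non}
For every $k\ge1$ there is a minor-closed family $\cF_k\subseteq\TW(2k)$ such that
\begin{enumerate}
\item every subfamily of $\cF_k$ closed under 2-sums lies in $\TW(2)$, and
\item $\cF_k\not\embeds\{K_{2k+1}\text{-minor-free graphs}\}$.
\end{enumerate}
In particular, $\cF_k\not\embeds\TW(2k-1)$ and $\cF_2\not\embeds\mathsf{Planar}$.
\end{theorem}

The proof of Theorem \ref{thm:main} builds a diamond by alternating series and parallel compositions. It shows that undoing one composition {\em adds} $O(\log r)$ to the distortion. To keep the induction free of losses, we require a pattern to occur between every pair of vertices of a biconnected subgraph.

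If a pattern never occurs twice in parallel, then its smallest occurrences carry a tree-like metric, and we peel them off. If it never occurs twice in series, its occurrences may carry a complicated metric, and peeling fails. In that case we show that a random partition can avoid them. An edge then pays only at a bounded number of scales before it leaves every occurrence of the pattern.

We use no structure theorem; for work on the structure of graphs excluding a series-parallel minor, see \cite{CCDSY}. We do not know whether the factor $\log r$ can be removed, so for arbitrary graphs a gap between $k$ and $k^2$ remains. Our trees need not be subgraphs of $G$, and we make no claim about running time.

\subsection{Preliminaries}

\noindent{\bf Graphs.}
Graphs are finite and simple. A {\em metric graph} is a connected graph with positive edge lengths $\len$; it is {\em unweighted} if all lengths are $1$. A subgraph carries its own shortest-path metric. We write $N(c,\rho)$ for the closed ball of radius $\rho$ about $c$. Trees may have additional vertices. We write $a\lesssim b$ for $a=O(b)$.

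A {\em model} of a minor consists of its disjoint connected branch sets. A graph is {\em biconnected} if it is connected, has at least two vertices and has no cut vertex. The {\em blocks} of a graph are its maximal biconnected subgraphs. By Menger's theorem, two vertex sets of size at least two in a biconnected graph are joined by two disjoint paths.

\medskip\noindent{\bf Known results.}
We use the following three theorems.

\begin{theorem}[\cite{GNRS}]\label{thm:gnrs}
Outerplanar graphs have $\ct\le\alpha_0$ for an absolute constant $\alpha_0$. Every stochastic $D$-embedding of the unweighted graph $\diamondsuit_k$ into trees has $D\gtrsim k$.
\end{theorem}

\begin{theorem}[\cite{CF}]\label{thm:cf}
Let $G$ be $K_r$-minor-free with non-negative edge lengths, and let $\Delta>0$. There is a random partition of $V(G)$ into sets of $d_G$-diameter at most $\Delta$ which separates each pair $x,y$ with probability $O(\log r)\cdot d_G(x,y)/\Delta$.
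\end{theorem}

(Edges of length zero are handled by contracting them.)

\begin{theorem}[\cite{ADDJS}]\label{thm:spanner}
Every metric graph has a spanning subgraph of girth at least $5$ in which distances grow by a factor of at most $3$.
\end{theorem}

\noindent{\bf Rooted embeddings.}
A metric graph $H$ is {\em $(C,D)$-embeddable} if for every root $o\in V(H)$ there is a random tree metric $d_T\ge d_H$ on $V(H)$ with
\[
\E\, d_T(o,x)\le C\, d_H(o,x)\quad(x\in V(H)),\qquad \E\, d_T(u,v)\le D\,\len(uv)\quad(uv\in E(H)).
\]
This gives a stochastic $D$-embedding. Suppose we root each block at its vertex nearest to $o$, embed the blocks, and glue the trees at the cut vertices. Then domination, the bound from the root, and the bound for each edge are inherited. So it suffices to treat blocks.

The next lemma is a version of the peeling lemma of \cite{LS09}, whose partition follows \cite{LN}. Tracking distances from the root makes its loss additive.

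\begin{lemma}\label{lem:peel}
Let $H$ be a $K_r$-minor-free metric graph, and let $\emptyset\ne A\subseteq V(H)$. Suppose that $(A,d_H)$ has a stochastic $\alpha$-embedding into trees, and let $C\ge15\alpha$. If $H[N(z,\rho)]$ is $(C,D)$-embeddable whenever $z\notin A$ and $\rho\le d_H(z,A)/10$, then $H$ is $(C,D+O(C\log r))$-embeddable.
\end{lemma}

\begin{proof}
Write $d=d_H$ and fix $o$. Hanging $o$ from a nearest point of $A$, we may assume that $o\in A$, with $3\alpha$ in place of $\alpha$. Put $\omega=d(\cdot,A)$. Give $uv$ the new length $\len(uv)/\max\{\omega(u),\omega(v)\}$, or $1$ if $u,v\in A$. Apply Theorem \ref{thm:cf} with $\Delta=1/11$.

A path of length $L$ from $x$ has new length at least $L/(\omega(x)+L)$. So the points of $A$ are singleton parts, and every other part $P$ lies in the ball of radius $\omega(z_P)/10$ about an arbitrary $z_P\in P$. Embed this ball independently, with root $z_P$, and represent the points of $P$ by their copies in its tree. Join $z_P$, by an edge of length $\omega(z_P)$, to a nearest point $a_P$ of $A$ in the tree on $A$. The result dominates $d$.

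Condition on the partition. For $x\in P$ we have $\omega(z_P)\le\frac{10}9\omega(x)$, so
\[
d(x,a_P)\le2\omega(x),\qquad \E\, d_T(x,a_P)\le(1+C/10)\,\omega(z_P)\le C\omega(x)/5 .
\]
As $\omega(x)\le d(o,x)$, we get $\E\, d_T(o,x)\le(9\alpha+C/5)\,d(o,x)\le C\,d(o,x)$. An edge inside a part has expected length at most $D\,\len(uv)$. An edge between parts has expected length $O(C)(\len(uv)+\max\{\omega(u),\omega(v)\})$. Multiplying by the probability that it is cut gives $O(C\log r)\,\len(uv)$.
\end{proof}

\section{Warm-up: Embedding $K_{2,t}$-minor-free graphs into trees}

This special case shows the shape of the main induction, and it will be used there with $t=11$. Fix $t\ge2$.

\begin{theorem}\label{thm:k2t}
Graphs with no $K_{2,t}$ minor have $\ct=O_t(1)$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:spanner} we may assume girth at least $5$. For distinct $a,b\in V(K)$, let $w(K;a,b)$ be the largest $p$ for which there are disjoint connected sets $U\ni a$, $V\ni b$, $W_1,\dots,W_p$ with each $W_i$ adjacent to both $U$ and $V$. Call a biconnected graph {\em $p$-wide} if $w\ge p$ for all pairs. No subgraph is $t$-wide.

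We show by induction on $p$ that the graphs under consideration with no $p$-wide subgraph are $(15\alpha_0,O_{t,p}(1))$-embeddable. For $p=0$ such a graph is a single vertex. For the step, let $K$ be biconnected with $w(K;a,b)\le p$. We find an isometric outerplanar subgraph $O$ such that $K-V(O)$ has no $p$-wide subgraph. Theorem \ref{thm:gnrs} and Lemma \ref{lem:peel} then finish the step.

We define {\em sections} recursively, starting with $(K;a,b)$. In a section $(L;u,v)$, choose a shortest $u$-$v$ path $P$. For an edge $xy$ of $P$, consider the components of $L-V(P)$ whose neighborhood is exactly $\{x,y\}$. If there are any, then together with their edges to $x$ and $y$ they form a new section with terminals $x,y$. The other components of $L-V(P)$ are {\em left over}. Every section has $w(L;u,v)\le p$, since $U$ and $V$ can be extended along the path of the parent section.

Let $O$ be the union of the chosen paths. Each new path is an ear on an earlier edge, with at most one ear per edge, so $O$ is outerplanar. It is isometric by induction from the smallest sections. Indeed, a chord of $P$, or an excursion through a left-over component, can be replaced by a subpath of $P$.

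The components of $K-V(O)$ are the left-over ones. Suppose that one of them, $Z$, arising in $(L;u,v)$, contains a $p$-wide subgraph $Q$. Take disjoint paths $R_1,R_2$ from $Q$ through $Z$ to $P$, ending at $x_1$ and $x_2$ in this order. Through these paths $Q$ supplies $p$ sets $W_i$ for $(L;u,v)$. We find one more, a contradiction.

If $x_1,x_2$ are not consecutive on $P$, use the interior of $P[x_1,x_2]$. Otherwise $Z$ has a third neighbor $x_3$, which by symmetry comes after $x_2$. Follow a path $R_3$ from $x_3$ through $Z$ to its first vertex $y$ in $Q\cup R_1\cup R_2$. If $y\notin R_1$, we can reroute $R_2$ to end at $x_3$, which is the previous case. So let $y\in R_1$. If $R_3$ has an interior, that is the additional set. If not, join $Q$ to $P[u,x_2]$ by $R_2$, and to $P[x_3,v]$ by $R_1$ up to $y$ followed by $yx_3$. Now the interior of $R_1[y,x_1]$ or of $P[x_2,x_3]$ will do. One of them is non-empty, since $yx_1x_2x_3$ is not a 4-cycle.
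\end{proof}

We need a version for terminals, with a constant that does not depend on the rest of the graph.

\begin{theorem}\label{thm:term}
Let $G$ be an unweighted graph and $\emptyset\neq A\subseteq V(G)$. Suppose there are no disjoint connected sets $U,V,W_1,\dots,W_t$ such that each $W_i$ meets $A$ and is adjacent to $U$ and $V$. Then $(A,d_G)$ has a stochastic $O_t(1)$-embedding into trees.
\end{theorem}

\begin{proof}
Write $d=d_G$. We first claim that, for each integer $\Delta\ge1$, there is a random partition into connected parts that cuts each edge with probability at most $3/\Delta$, and in which every part meeting $A$ has $d$-diameter at most $11t\Delta$.

As in \cite{KPR}, to {\em chop} by an integer-valued 1-Lipschitz function $g$ is to divide $\mathbb Z$ into intervals of $\Delta$ integers, with a uniform offset, and delete the edges whose ends have values in different intervals. Chop by the distance $g_1$ from a vertex. Chop each resulting component $L$ by the distance $g_2$ in $L$ from one of its vertices. Let $K\subseteq L$ be a component, with $g_1(L)$ in the interval $[\rho,\rho+\Delta)$ and $g_2(K)$ in the interval $[\sigma,\sigma+\Delta)$.

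If $\rho\le0$ or $\sigma\le\Delta$, then $K$ has diameter at most $4\Delta$. Otherwise put $U=\{g_1<\rho\}$ and $V=\{x\in L:g_2(x)<\sigma-\Delta\}$. For $a\in A\cap K$, let $W_a$ be the union of two geodesics from $a$, one descending to $g_1=\rho$ and one descending in $L$ to $g_2=\sigma-\Delta$. The first is shorter than $\Delta$, so it avoids $V$. Thus $W_a\subseteq N(a,2\Delta)$ is disjoint from, and adjacent to, both $U$ and $V$. By hypothesis, $A\cap K$ has no $t$ points at mutual distance more than $4\Delta$. In all cases, $t$ balls of radius $4\Delta$ cover $A\cap K$. Finally, chop each $K$ that meets $A$ by $d(\cdot,A\cap K)$. A component meeting $A$ is connected and covered by $t$ balls of radius $5\Delta$, which proves the claim.

We now run the retraction algorithm of Englert et al.\ \cite{EGK}. Start with $f(a)=a$ for $a\in A$. In round $i=0,1,\dots$, sample an independent partition with $\Delta=2^i$. In each part meeting $A$, give every component of unassigned vertices the $f$-value of an assigned neighbor in that part. The fibers of $f$ are connected, and a vertex assigned in round $i$ has $d(x,f(x))\le22t2^i$.

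Fix an edge $uv$, and put $\omega=d(u,A)+1$. Let $q$ be least with $2^q\ge24\omega$. Let $J\ge q$ be the first round from $q$ on that cuts neither $uv$ nor a fixed shortest path from $u$ to $A$. Each such round qualifies with probability at least $7/8$. Both $u$ and $v$ are assigned by round $J$, so $d(f(u),f(v))\le45t2^J$. If $u$ or $v$ is in $A$, this has expectation $O(t)$.

Otherwise, $f(u)\ne f(v)$ requires that $uv$ be cut in the first round $i$ that assigns one of its ends. This round has $i<J$ and $2^i\ge\omega/(13t)$. By independence,
\[
\E\, d(f(u),f(v))\lesssim t\sum_{i\,:\,2^i\ge\omega/(13t)}2^{-i}\cdot 8^{-\max\{0,i-q\}}\cdot2^{\max\{i,q\}}=O(t^2).
\]
Contract the fibers of $f$, and give each resulting edge $aa'$ length $d(a,a')$. This is a stochastic $O(t^2)$-embedding of $(A,d)$ into $K_{2,t}$-minor-free graphs. Apply Theorem \ref{thm:k2t}.
\end{proof}

\section{Embedding graphs without large diamonds into trees}

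Let $X_0$ be an edge, with its ends as terminals. Let $X_{j+1}$ consist of two copies of $X_j$, joined in series if $j$ is even and in parallel if $j$ is odd. Then $X_{2k}=\diamondsuit_k$.

A biconnected graph $Q$ is {\em $j$-rich} if for all distinct $a,b\in V(Q)$ it has a model of $X_j$ with $a$ and $b$ in the branch sets of the two terminals. By Menger's theorem,
\begin{equation}\label{eq:super}
\text{a biconnected graph with a $j$-rich subgraph is $j$-rich.}
\end{equation}
Let $\alpha$ be the constant of Theorem \ref{thm:term} for $t=11$, and fix $C=30\alpha$.

\begin{proposition}\label{prop:step}
Let $B$ be an unweighted biconnected $K_r$-minor-free graph that is not $(j+1)$-rich. If every connected subgraph of $B$ with no $j$-rich subgraph is $(C,D)$-embeddable, then $B$ is $(C,D+O(\log r))$-embeddable. The implied constant is absolute.
\end{proposition}

We may assume that $B$ is $j$-rich. Until Section \ref{sec:finish}, ``rich'' means $j$-rich.

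\subsection{The parallel step}

Suppose that $j$ is odd.

\begin{lemma}\label{lem:par}
There are no disjoint connected sets $U,V,W_1,\dots,W_{11}$ in $B$ such that each $W_i$ is adjacent to $U$ and $V$ and contains a rich subgraph $Q_i$.
\end{lemma}

\begin{proof}
Suppose there are, and enlarge them to a partition of $V(B)$. Given distinct $a,b$, we find a model of $X_{j+1}$ rooted at them.

We first arrange that $a\in U$ and $b\in V$, with four sets $W_i$ remaining. If $a,b$ lie in different parts, merge at most two of the $W_i$ into $U$ and $V$, swapping the names of $U$ and $V$ if necessary. If they lie in one part, we may assume it is $U$, with ten $W_i$ remaining. Two disjoint paths from $\{a,b\}$ to $V(B)\setminus U$ let us split $U$ into connected sets $U_a\ni a$ and $U_b\ni b$, each with a neighbor outside $U$. By symmetry, $U_a$ is adjacent to five of the $W_i$. Merge the other $W_i$ into $V$. Then merge $U_b$ into $V$, together with one more $W_i$ if this is needed for connectivity. In every case we may merge further until exactly four $W_i$ remain.

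Fix $i$, and contract each part other than $W_i$ to a vertex. No single vertex separates $Q_i$ from the contracted vertices. A vertex of $W_i$ does not, since $B$ is biconnected. A contracted vertex does not, since $W_i$ is connected and adjacent to both $U$ and $V$. So two disjoint paths lead from $Q_i$ through $W_i$ to different parts. We may assume that one ends in $U$: follow a path from $U$ through $W_i$ until it meets $Q_i$ or one of the two paths, and reroute. Let $Y_i\neq U$ be the part where the other path ends.

Among the six pairs of indices, some pair $i,i'$ has $Y_i\ne W_{i'}$ and $Y_{i'}\ne W_i$. Merge the other two sets into $V$. Now $Q_i$ and $Q_{i'}$ give two parallel copies of $X_j$ between $U$ and $V$. So $B$ is $(j+1)$-rich, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step} for odd $j$]
List the pairs $(c,\rho)$, with $\rho$ an integer, such that $N(c,\rho)$ contains a rich subgraph, in order of non-decreasing $\rho$. Select $(c,\rho)$ if $d_B(c,c')>2(\rho+\rho')$ for all previously selected $(c',\rho')$. Let $A$ be the set of selected centers. Every listed pair has $d_B(c,A)\le4\rho$. So a ball $N(z,\rho)$ with $z\notin A$ and $\rho\le d_B(z,A)/10$ contains no rich subgraph, and is $(C,D)$-embeddable.

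Contract each selected ball to its center. The distance between two selected balls is at least half the distance between their centers. So distances within $A$ shrink by a factor of at most $2$. By Lemma \ref{lem:par}, Theorem \ref{thm:term} applies to the contracted graph with $t=11$. Hence $(A,d_B)$ has a stochastic $2\alpha$-embedding into trees. Apply Lemma \ref{lem:peel}.
\end{proof}

\subsection{The series step}

Suppose that $j$ is even. A {\em necklace} consists of five disjoint rich subgraphs $Q_1,\dots,Q_5$, distinct vertices $p_i,q_i\in V(Q_i)$, and disjoint paths from $q_i$ to $p_{i+1}$ (indices modulo $5$) whose interiors avoid all the $Q_i$.

\begin{lemma}\label{lem:neck}
$B$ contains no necklace.
\end{lemma}

\begin{proof}
A necklace is biconnected. Let $a,b$ be distinct vertices of it. If they lie in one $Q_i$, link them to $p_i,q_i$ by disjoint paths and go around the necklace. Otherwise, at least three of the $Q_i$ contain neither vertex, and one of the two ways around from $a$ to $b$ crosses two of these. Either way we get two copies of $X_j$ in series. By \eqref{eq:super}, $B$ would be $(j+1)$-rich.
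\end{proof}

Fix the root $o$ of $B$, and put $\kappa=2^{-10}$ and $\eps=2^{-18}$.

\medskip\noindent{\bf Pieces and hulls.}
A {\em piece} is a pair $(H,z)$, where $H$ is a connected subgraph of $B$, $z\in V(H)$, and some $o$-$z$ path in $B$ meets $H$ only in $z$. Given a piece, distances $d$ and balls refer to $H$. The {\em height} of a vertex is $|v|=d(z,v)$, and that of an edge is $|uv|=\max\{|u|,|v|\}$. The {\em hull} of a ball is
\[
\hull(c,\rho)=\{v\in V(H):\text{every $o$-$v$ path in $B$ meets }N(c,\rho)\}.
\]
Separation is measured in $B$, so that hulls only shrink when we pass to a smaller piece. Every $v\in\hull(c,\rho)$ has the following properties.

\begin{enumerate}
\item[(H1)] If a path of $B$ avoiding $N(c,\rho)$ joins $v$ to $u\in V(H)$, then $u\in\hull(c,\rho)$.
\item[(H2)] $\hull(v,\rho')\subseteq\hull(c,\rho+\rho')$.
\item[(H3)] Every $z$-$v$ path in $H$ meets $N(c,\rho)$. Hence $|v|\ge|c|+d(c,v)-2\rho$, and $\hull(c,\rho)$ induces a connected subgraph of $H$.
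\end{enumerate}

Property (H1) is immediate. It gives $N(v,\rho')\subseteq\hull(c,\rho+\rho')$, and (H2) follows. For (H3), prepend the $o$-$z$ path from the definition of a piece. The connectivity then follows from (H1).

Fix once and for all an end $u_e$ of each edge $e$ of $B$. For $e\in E(H)$, let $\varrho_H(e)$ be the least integer $\rho\ge1$ such that $e$ lies in a rich subgraph of $H[\hull(u_e,\rho)]$, or $\infty$ if there is none. Define the potential
\[
\varphi_H(e)=\begin{cases}0&\text{if }\varrho_H(e)=\infty,\\[2pt]
1+\#\{i\in\{0,\dots,18\}:|e|\ge2^i\varrho_H(e)\}&\text{otherwise.}\end{cases}
\]
When we pass to a smaller piece, $\varrho$ cannot decrease. So $\varphi(e)$ cannot increase unless the height of $e$ does. As $\varphi\le20$, the next lemma, applied to $(B,o)$, proves Proposition \ref{prop:step} for even $j$.

\begin{lemma}\label{lem:series}
There is $\Lambda=O(\log r)$ such that every piece $(H,z)$ has a random tree metric $d_T\ge d_H$ with
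\[
\E\, d_T(z,v)\le C|v|\quad(v\in V(H)),\qquad\E\, d_T(u,v)\le D+\Lambda\,\varphi_H(uv)\quad(uv\in E(H)).
\]
\end{lemma}

\noindent{\bf Frozen edges.}
Fix a piece. A vertex is {\em low} if its height is less than $1/\eps$. A vertex $v$ is {\em remote} if there is a vertex $c$ that is not low, called a {\em witness}, with
\[
v\in\hull(c,\kappa|c|)\quad\text{and}\quad d(c,v)>10\kappa|c|.
\]
By (H3), $|v|>(1+8\kappa)|c|$. So remote vertices and their neighbors are not low. An edge $e$ with no low end is {\em frozen} if it has a remote end or $\varrho_H(e)\le\eps|e|$. Define new lengths by
\[
\len^*(e)=\begin{cases}1&\text{if $e$ has a low end,}\\0&\text{if $e$ is frozen,}\\1/|e|&\text{otherwise.}\end{cases}
\]
The heart of the argument is that frozen edges create no long shortcuts.

\begin{lemma}\label{lem:short}
If $x$ and $y$ are not remote and are joined in $H$ by a path $\pi$ with $\len^*(\pi)\le\eps/2$, then $d(x,y)\le40\kappa|x|$.
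\end{lemma}

\begin{proof}
Put $n=|x|$, and suppose that $d(x,y)>40\kappa n$. No vertex of $\pi$ is low, so $\kappa n\ge256$. Put $R=\lceil20\kappa n\rceil$. Let $c$ be the last vertex of $\pi$ with $d(x,c)=R$, let $\pi'=\pi[c,y]$, and let $\gamma$ be a geodesic from $x$ to $c$. Every vertex of $\pi'$ after $c$ has distance more than $R$ from $x$.

All heights in $N(c,\kappa n)$ lie in $[0.97n,1.03n]$. Both $x$ and $y$ are farther than $10\kappa|c|$ from $c$, and neither is remote. So, with $L=\kappa n/2$,
\begin{equation}\label{eq:out}
x,y\notin\hull(c,L).
\end{equation}

{\em Step 1: No vertex of $N(c,\kappa n)$ is remote.}
Suppose that $v$ is, with witness $c'$, and put $\rho'=\kappa|c'|\le1.03\kappa n$. We have $d(c',v)>7\kappa n$. This holds by definition if $|c'|\ge0.7n$, and by comparing heights otherwise. So a geodesic from $v$ to $c$ stays farther than $6\kappa n$ from $c'$, and $c\in\hull(c',\rho')$ by (H1).

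If $x\in\hull(c',\rho')$, then $d(x,c')\le10\rho'$, as $x$ is not remote. Otherwise $\gamma$ meets $N(c',\rho')$, and $d(x,c')\le R-6\kappa n+2\rho'$. In both cases $d(x,c')\le R-3\kappa n$, so $\pi'$ avoids $N(c',\rho')$. By (H1), $y\in\hull(c',\rho')$, and hence $d(y,c')\le10\rho'$. This gives $d(x,y)<40\kappa n$, a contradiction.

\smallskip
{\em Step 2: Rich subgraphs along $\pi'$.}
Let $g(v)$ be the least integer $\rho\ge0$ with $v\in\hull(c,\rho)$. Then $g(c)=0$ and $g(v)\le d(c,v)$. By (H2), $g$ changes by at most $1$ along an edge of $H$. Put $s=\lceil2\eps n\rceil$, so that $22s\le L$. By \eqref{eq:out}, $g(x),g(y)>22s$.

Call an edge $uv$ of $\pi'$ {\em rising} if $g(u)<g(v)\le22s$. By (H1), such an edge has $u\in N(c,g(u))$. So it lies in $N(c,\kappa n)$, has no remote end, and has height at most $2n$. Since $\len^*(\pi)\le\eps/2$, at most $\eps n<s$ rising edges are not frozen. Thus any $s$ rising edges include an edge $e$ that lies in a rich subgraph of $H[\hull(u_e,s)]$.

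We claim that if $u\in\pi'$ and $4s\le g(u)\le21s$, then
\begin{equation}\label{eq:local}
\hull(u,s)\cap\gamma=\emptyset,\qquad|g(w)-g(u)|\le s\quad\text{for all }w\in\hull(u,s).
\end{equation}
The bound $g(w)\le g(u)+s$ is (H2), and it shows that $x\notin\hull(u,s)$. A vertex of $\gamma$ in $N(u,s)$ would be at distance at least $R-s$ from $x$, hence within $s$ of $c$. This would give $g(u)\le2s$. So $\gamma$ avoids $N(u,s)$, and by (H1) it avoids $\hull(u,s)$.

Now suppose that $w\in\hull(u,s)$ has $g(w)<g(u)-s$. The set $\hull(c,g(w))$ is connected and contains $c$ and $w$. It avoids $N(u,s)$, where $g\ge g(u)-s$. By (H1), $c\in\hull(u,s)$, which contradicts $c\in\gamma$. This proves \eqref{eq:local}.

\smallskip
{\em Step 3: A necklace.}
Put $q_0=c$. For $i=1,\dots,5$, follow $\pi'$ from $q_{i-1}$ until $g$ first equals $(4i+1)s$. This segment has $s$ rising edges with values in $[4is,(4i+1)s]$. So one of them lies in a rich subgraph $Q_i$ given by Step 2. By \eqref{eq:local}, $Q_i$ avoids $\gamma$, and
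\[
g(V(Q_i))\subseteq[(4i-1)s,(4i+2)s].
\]
Let $p_i$ be the first vertex of $\pi'[q_{i-1},y]$ in $Q_i$, and let $q_i$ be the last. They are distinct, because $Q_i$ contains an edge of this path. Also $g(q_i)<4(i+1)s$, so the construction can continue.

The $Q_i$ are disjoint, since their ranges of $g$ are. The links $\pi'[q_{i-1},p_i]$ are disjoint subpaths of $\pi'$. On the $i$-th link $g\le(4i+1)s$, so it avoids $Q_l$ for $l>i$. By the choice of $p_i$ and of the $q_l$, its interior also avoids $Q_l$ for $l\le i$. All the $Q_i$ and all the links lie in $\hull(c,L)$.

By \eqref{eq:out}, both $y$ and $x$ are joined to $o$ by paths of $B$ that avoid $N(c,L)$, and hence avoid $\hull(c,L)$. Walk from $q_5$ along $\pi'$ to $y$, along these paths to $x$, along $\gamma$ to $c$, and along the first link to $p_1$. This walk meets the $Q_i$ only in $q_5$ and $p_1$, and it avoids the other four links. It therefore closes a necklace, contradicting Lemma \ref{lem:neck}.
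\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:series}]
We use induction on $|V(H)|$; one vertex is trivial. If $H$ has several blocks, each of them is a piece when rooted at its vertex nearest to $z$. Heights do not increase, so we can glue the trees given by induction. If $H$ is biconnected and not rich, then it has no rich subgraph by \eqref{eq:super}, and the hypothesis of Proposition \ref{prop:step} applies. So let $H$ be rich. Then $\varphi_H\ge1$ on all edges.

Apply Theorem \ref{thm:cf} to $\len^*$ with $\Delta=\eps/2$. Frozen edges are never cut, and low vertices are singleton parts. For each part $P$ we find a piece $(H_P,z_P)$, where $H_P$ is a proper induced subgraph of $H$ containing $P$, such that:
\begin{enumerate}
\item[(a)] $d_{H_P}(z_P,v)\le|v|-|z_P|/2$ for all $v\in V(H_P)$;
\item[(b)] $\varphi_{H_P}(e)\le\varphi_H(e)-1$ for every edge $e$ inside $P$ that is not frozen.
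\end{enumerate}

A singleton part is its own piece. Let $P$ be any other part. If $v\in P$ is remote, follow a geodesic from $v$ toward $z$ to its first non-remote vertex $u$. The edges traversed are frozen, so $u\in P$. Thus $P$ has a non-remote vertex $x$. Put $n=|x|$ and $\rho=100\kappa n\le n/10$. Let $H_P=H[\hull(x,\rho)]$, and let $z_P$ be a vertex of least height in $N(x,\rho)$.

We check that $P\subseteq V(H_P)$. By Lemma \ref{lem:short}, the non-remote vertices of $P$ lie in $N(x,40\kappa n)$. Let $v\in P$ be remote, and let $u$ be as above. Let $v'$ be the vertex before $u$ on the geodesic, let $c'$ be a witness for $v'$, and put $\rho'=\kappa|c'|$. By (H1), $u\in\hull(c',\rho')$, so $d(c',u)\le10\rho'$. Also $|c'|\le|u|\le1.04n$, so $N(c',\rho')\subseteq N(x,\rho)$. On the geodesic between $v'$ and $v$, all heights exceed $|c'|+\rho'$. So (H1) gives $v\in\hull(c',\rho')\subseteq V(H_P)$.

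Next let $v\in V(H_P)$. By (H3), a geodesic from $z$ to $v$ has a last vertex in $N(x,\rho)$. By (H1), it stays in $H_P$ from there on. Hence $|v|\ge|z_P|\ge0.9n$, and
\[
d_{H_P}(z_P,v)\le2\rho+|v|-|z_P|\le|v|-|z_P|/2 .
\]
This proves (a). It also shows that $z\notin V(H_P)$, and that a geodesic from $z$ to $z_P$ meets $H_P$ only in $z_P$. So $(H_P,z_P)$ is a piece.

For (b), let $e$ be an edge inside $P$ that is not frozen. Its ends are not remote, so they lie in $N(x,40\kappa n)$. Its new height is therefore at most $2\rho\le|e|/2$. We know that $|e|<2^{18}\varrho_H(e)$. If $|e|\ge\varrho_H(e)$, halving the height lowers the count in the definition of $\varphi$. Suppose instead that $|e|<\varrho_H(e)$. By (H2), $V(H_P)\subseteq\hull(u_e,|e|)$. So $e$ lies in no rich subgraph of $H_P$, and its potential drops to $0$. This proves (b).

Now embed the pieces independently by induction. Represent each $v\in P$ by its copy in the tree of $H_P$, and join $z_P$ to $z$ by an edge of length $|z_P|$. The resulting tree $T$ dominates $d_H$. Conditioned on the partition, (a) gives
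\[
\E\, d_T(z,v)\le|z_P|+C(|v|-|z_P|/2)\le C|v|.
\]
So a cut edge $e$ has conditional expected length at most $2C|e|$. There are three kinds of edges.
\begin{itemize}
\item An edge with a low end is cut. It costs at most $2C(1/\eps+1)\le\Lambda$.
\item A frozen edge is not cut. By (a), its potential does not increase.
\item Any other edge is cut with probability $O(\log r)/(\eps|e|)$, which contributes at most $\Lambda$. If it is not cut, then by (b) it costs at most $D+\Lambda(\varphi_H(e)-1)$.
\end{itemize}
These bounds hold for a suitable $\Lambda=O(\log r)$, and they complete the induction.
\end{proof}

\subsection{Completing the proof}\label{sec:finish}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a model of $\diamondsuit_k$ in $G$. Give tiny lengths to spanning trees of the branch sets, length $1$ to one representative of each edge of $\diamondsuit_k$, and huge lengths to the remaining edges. Theorem \ref{thm:gnrs} yields the lower bound.

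For the upper bound we may assume $r\ge4$. Scale the lengths to be at least $1$, round them up, and subdivide to obtain an unweighted graph $G'$. This loses a factor of at most $2$. A minor of minimum degree at least three, parallel edges allowed, survives the suppression of vertices of degree two. So $G'$ is $K_r$-minor-free. Also $\dia(G')\le k+1$, because $\diamondsuit_{m+1}$ contracts to $\diamondsuit_m$ with doubled edges.

A connected graph with no $0$-rich subgraph is a single vertex. By Proposition \ref{prop:step} applied to blocks, and induction on $j$, every connected subgraph of $G'$ with no $j$-rich subgraph is $(C,O(j\log r))$-embeddable. Since $G'$ has no $(2k+4)$-rich subgraph, the upper bound follows. Finally, $G$ excludes $K_r$ for $r=|V(\diamondsuit_{k+1})|\le4^{k+1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The graph $H$ is a subgraph of one built from an edge by $h-2$ times adding a vertex adjacent to both ends of an edge. Each such addition needs one more level of the diamond, so $H$ is a minor of $\diamondsuit_{h-2}$. It is also a minor of $K_h$. This gives the first claim, and with Theorem \ref{thm:gnrs} the second.

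Next, $\diamondsuit_{m+4}$ has a model of $K_{2,3}$ in which each of the three middle branch sets has a $\diamondsuit_m$ minor. To see this, view it as $\diamondsuit_2$ with each edge replaced by $\diamondsuit_{m+2}$. Use three of the copies at one terminal, and note that $\diamondsuit_{m+2}$ contains a $\diamondsuit_m$ avoiding its terminals.

In a plane graph, one of these three sets avoids the outer face. So deleting the outer vertices lowers $\dia$ by at most $4$, and $k$-outerplanar graphs have $\dia=O(k)$. Likewise, three disjoint connected subgraphs of pathwidth at least $p$ attached to a common vertex force pathwidth at least $p+1$ \cite[Lemma 4.1]{LS13}. So graphs of pathwidth $k$ have $\dia=O(k)$, and they exclude $K_{k+2}$.
\end{proof}

\section{$\cF_k\not\embeds\TW(2k-1)$}

We now prove Theorem \ref{thm:non}. Let $\cF_0$ consist of the edgeless graphs. Given $\cF_{k-1}$, start with one {\em live} edge and repeat the following operation. Delete a live edge $uv$. Add a new graph $Z$, called a {\em rim}, consisting of a member of $\cF_{k-1}$ and any number of isolated vertices. Join every vertex of $Z$ to both $u$ and $v$ by live edges. Rim edges are not live.

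Let $\cF_k$ consist of all minors of the graphs generated in this way. A one-vertex rim subdivides a live edge. The sets $V(Z)\cup\{u,v\}$ are the bags of a tree decomposition in which adjacent bags meet in the ends of a formerly live edge. By induction, $\cF_k\subseteq\TW(2k)$.

Let $M_0$ be an edge, and let $M_k$ be a $K_4$ with a copy of $M_{k-1}$ glued along each of its six edges. A graph of treewidth at least $3$ has a $K_4$ minor, so its iterated 2-sums contain every $M_k$ as a minor. Part 1 of the theorem therefore follows from the next lemma.

\begin{lemma}
$M_k\notin\cF_k$.
\end{lemma}

\begin{proof}
This is clear for $k=0$. Suppose that a generated graph $G$ has a model of $M_k$. The four branch sets of the central $K_4$ are pairwise adjacent. By the Helly property of subtrees, some bag $V(Z)\cup\{u,v\}$ meets all four. Together, $u$ and $v$ meet the models of at most five of the six copies of $M_{k-1}$. So some copy has a model in $G-\{u,v\}$ with two branch sets meeting $Z$.

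In $G-\{u,v\}$, everything else connected to $Z$ hangs from $Z$ at single vertices. Since $M_{k-1}$ is biconnected, the model restricts to a model in $Z$. Thus $M_{k-1}\in\cF_{k-1}$, a contradiction.
\end{proof}

A {\em $\rho$-fat model} of $K_m$ (see \cite{GP}) consists of connected subgraphs $B_1,\dots,B_m$ and paths $P_{ab}$ from $B_a$ to $B_b$. Any two of these must be at distance at least $\rho$, except for a path and the two subgraphs that it joins. The next lemma adds over scales, as in \cite{GNRS,CG,CJLV}. The new point is that the recursion on live edges is used only to keep two apices attached to a rim, whose hardness comes from a separate induction.

\begin{lemma}\label{lem:fat}
For all $k\ge0$ and $D,\eta>0$ there are a metric graph $G\in\cF_k$ and numbers $0<\rho_1\le\rho_2$ with the following property. Let $\lambda:E(G)\to[0,\infty)$ be random, with $\E\lambda(e)\le D\,\len(e)$ for all $e$. Then, with probability at least $1-\eta$, for some $\rho\in[\rho_1,\rho_2]$ there is a $\rho$-fat model of $K_{2k+1}$ all of whose edges have $\lambda<\rho/2$.
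\end{lemma}

\begin{proof}
For $k=0$ take one vertex. For the step, take the graph $Z_0$ for $(k-1,D,\eta/2)$, scaled so that its $\rho_1$ is $1$. Choose $R\ge3\rho_2+\mathrm{diam}(Z_0)$. Let $Z$ be $Z_0$ with an isolated vertex $x_*$ added, and put $n=|V(Z)|$.

Form $J$ by joining each vertex of $Z$ to each of two terminals $s,t$ by a {\em spoke}. A spoke is a path of total length $R$ made of $N$ equal live edges, where $3$ divides $N$. Starting from $J$, perform $L$ rounds in which each live edge is replaced by a copy of $J$, scaled so that its terminal distance equals the length of that edge. Call the result $G$; it lies in $\cF_k$. Copies of level $i$ are scaled by $q^i$, where $q=1/(2N)$. The distance from $s$ increases at unit rate along live edges and is constant along rim edges. It follows that replacements preserve distances, and that every copy is isometrically embedded.

A {\em random route} through a copy picks a uniform rim vertex, follows its two spokes, and continues recursively. Let $\Pi$ be a random route from $s$ to $t$, independent of $\lambda$. It crosses $q^{-i}$ copies of level $i$, and $\E\sum_{e\in\Pi}\lambda(e)\le2RD$. The intervals $[q^i/2,\,q^{i-1}/2)$ for $1\le i\le L$ are disjoint. So for some $i$, the edges whose $\lambda$-value lies in the $i$-th interval contribute at most $2RD/L$ to this expectation.

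Call $e$ {\em long} if $\lambda(e)\ge q^i/2$. The expected number of long edges on $\Pi$ is at most
\[
\frac{2RD}{L}\cdot\frac2{q^i}+2RD\cdot\frac2{q^{i-1}}=q^{-i}\cdot4RD\left(\frac1L+q\right).
\]
So a random route through some fixed copy of level $i$ has at most $4RD(1/L+q)$ long edges in expectation. Choose $L$ and $N$ so that $n$ times this quantity is at most $\eta/2$. Then, with probability at least $1-\eta/2$, every spoke of this copy is represented by a geodesic with no long edge.

Rescale by $q^{-i}$, and now let $s,t$ denote the terminals of this copy. With probability at least $1-\eta/2$, its rim has a $\rho$-fat model of $K_{2k-1}$ with $1\le\rho\le R/3$ and $\lambda<\rho/2$. Suppose both events occur, and choose $x_a\in B_a$ for each $a$. Extend the model along the representing geodesics:
\begin{itemize}
\item Add to $B_a$ the first third of each spoke at $x_a$. The two middle thirds are $P_{as}$ and $P_{at}$.
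\item Let $B_s$ consist of the last thirds of the spokes from the $x_a$ and from $x_*$ to $s$. Define $B_t$ likewise.
\item Let $P_{st}$ be the remaining parts of the two spokes at $x_*$.
\end{itemize}
Every distance that must be checked is bounded below either by the corresponding distance in the old model or by $R/3$. So we have a $\rho$-fat model of $K_{2k+1}$ with $\lambda<\rho/2$. In the original scale, its fatness lies in $[q^L,R]$.
\end{proof}

To prove part 2, suppose that the graph of Lemma \ref{lem:fat} with $\eta=1/2$ has a stochastic $D$-embedding $f$ into $K_{2k+1}$-minor-free metric graphs $Y$. Put $\lambda(uv)=d_Y(f(u),f(v))$, and fix an outcome for which the fat model exists. Map each edge of the model to a geodesic of $Y$. Every vertex of such a geodesic is within less than $\rho/4$ of one of its ends. Since $f$ does not contract distances, sets at distance at least $\rho$ have disjoint images. The images therefore yield a $K_{2k+1}$ minor in $Y$, a contradiction. As $D$ was arbitrary, Theorem \ref{thm:non} follows.

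\end{document}
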